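\documentclass{amsart}

\title[Non-Dense Orbits]{Non-Dense Orbits of Holomorphic
Automorphisms of $\CC^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}

\def\d{{\delta}}
\def\e{{\epsilon}}
\def\r{{\rho}}
\def\O{{\Omega}}
\def\Aut{{\mathrm{Aut}}}
\def\Id{{\mathrm{Id}}}

\begin{document}

\begin{abstract}
We prove that no holomorphic automorphism of $\CC^k$, or of any
Stein manifold of dimension $k\ge 2$, has all of its orbits dense.
This settles the holomorphic case of Ulam's Problem 115 in the
Scottish Book. The non-dense orbits even have positive
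$(2k-3)$-dimensional measure in every open set. We also show that a
compact set can meet every orbit only if the manifold is covered by
basins of attracting and repelling cycles. For forward orbits we
obtain the sharp dimension bound $2k-1$, which is attained by
automorphisms whose orbits are all unbounded and recurrent.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a holomorphic automorphism of $\CC^k$, where $k\ge 2$.
The \emph{orbit} of a point $z$ is the set $\{f^n(z)\mid
n\in\ZZ\}$, and $f$ is called \emph{minimal} if every orbit is
dense. An automorphism can have many dense orbits. This paper is
about the points that are left over.

For homeomorphisms of Euclidean space the subject goes back to Ulam,
who asked in Problem 115 of the Scottish Book \cite{sb} whether all
orbits but one can be dense. Negative times are essential here. By a
theorem of Gottschalk \cite{go}, if every \emph{forward} orbit of a
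continuous self-map of a locally compact metric space is dense, then
the space is compact. For full orbits, Le Calvez and Yoccoz
\cite{ly} proved that the two-sphere with finitely many points
removed has no minimal homeomorphism. Hern\'andez-Corbato, Le Calvez
and Ruiz del Portal \cite{hlr} ruled out orientation reversing
minimal homeomorphisms of $\RR^3$. Both proofs use properties of the
fixed point index that are special to low dimensions.

In the holomorphic setting the emphasis has been on producing dense
orbits. A polynomial automorphism of $\CC^2$ has none (see the
introduction of \cite{al1}). Forn\ae ss and Sibony \cite{fs} showed
that a generic volume preserving automorphism of $\CC^k$ does have
one, and Peters, Vivas and Wold \cite{pvw} showed that it has a
dense stable manifold. Arosio and L\'arusson \cite{al1}, \cite{al2}
carried this theory over to Stein manifolds with the volume density
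property. These generic maps have periodic points, so they are not
minimal. A general automorphism need not have periodic points, and
we know of no earlier result that excludes minimality, even in
$\CC^2$.

We take up the following questions.

\noindent (a) Can every orbit be dense?

\noindent (b) Can a compact set meet every orbit?

\noindent (c) How small can the set of non-dense orbits be?

The main theorem answers Question (a) in the negative, in every
dimension and on every Stein manifold.

\begin{theorem}\label{main}
An automorphism $f$ of a connected Stein manifold $X$ of dimension
$k\ge 2$ is never minimal. Moreover, let $\O\subset X$ be an open
set with $f(\O)=\O$, for instance $X$ itself. Then the points whose
orbit is not dense in $\O$ have positive $(2k-3)$-dimensional
Hausdorff measure in every non-empty open subset of $\O$.
\end{theorem}

The argument resembles the way \cite{pvw} treats the places where an
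orbit leaves a ball. In Section 2 of that paper, excursions out of a
ball are used to show that pointwise attraction near a fixed point
is uniform. In its Section 3 the map is changed where two orbits
leave a large ball, one in forward and one in backward time. We look
at the same two exits, but we keep the map fixed and move the orbit.
A passage through a large ball has two ends, and in dimension at
least two both ends can be pushed outwards at once. If every orbit
were dense, an extremal passage would not allow this.

The same argument answers Question (b). A compact set can meet every
orbit only if each point tends to an attracting cycle in forward
time or to a repelling cycle in backward time. This is a two-sided
counterpart of Theorem 2 in the arXiv version of \cite{pvw}.

For forward orbits we answer Question (c) exactly: the least
possible Hausdorff dimension in $\CC^k$ is $2k-1$. The examples come
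from a Baire category argument as in \cite{pvw}. They have no
bounded orbit and no orbit that tends to infinity, so Theorem
\ref{main} cannot be proved by looking for orbits of either kind.
For full orbits we only locate the least dimension between $2k-3$
and $2k-1$.

Section 2 fixes notation and gives the lower bound for forward
orbits. Theorem \ref{main} is proved in Section 3, Question (b) is
treated in Section 4, and the examples are constructed in Section 5.

\section{Forward Orbits}

Throughout, $X$ is a connected Stein manifold of dimension $k\ge 2$.
We realize $X$ as a closed submanifold of some $\CC^\nu$ and put
$\r(z)=\|z\|^2$, which is a strictly plurisubharmonic exhaustion of
$X$. A subset of $X$ is \emph{bounded} if it is relatively compact.
We write $\HH^s$ for $s$-dimensional Hausdorff measure. Its null
sets are preserved by changes of coordinates.

The \emph{forward orbit} of $z$ is $\{f^n(z)\mid n\ge 0\}$, and the
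\emph{backward orbit} is the forward orbit under $f^{-1}$. We let
$N(f)$ be the set of points whose orbit is not dense in $X$, and
$N^+(f)$ the set of points whose forward orbit is not dense in $X$.

By a \emph{$d$-disc} in $\CC^k$ we mean a closed Euclidean ball in a
complex affine subspace of dimension $d$. Its interior and boundary
are taken in that subspace. The first half of the next proof is a
slicing argument of Shiffman \cite{sh}.

\begin{lemma}\label{discs}
Let $V\subset\CC^k$ be open, let $1\le d\le k$, and let $N\subset V$
satisfy $\HH^{2(k-d)+1}(N)=0$. Let $S$ be an open set containing
$V\setminus N$, and let $U$ be an open ball with $\overline U\subset
V$. Then there is a family of $d$-discs in $V$ such that:

\noindent (a) the union $G$ of the discs is compact,

\noindent (b) the union $\Gamma$ of their boundaries is a compact
subset of $S$,

\noindent (c) every point of $U$ is the center of one of the discs.
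\end{lemma}
\begin{proof}
Fix $p\in\overline U$ and move it to the origin. Consider the
manifold of pairs $(z,\Pi)$, where $\Pi$ is a $d$-dimensional linear
subspace and $z\in\Pi\setminus\{0\}$. It is a smooth bundle over
$\CC^k\setminus\{0\}$ with fibers of real dimension $2(d-1)(k-d)$.
Hence the pairs with $z\in N$ form a null set for
$\HH^{2d(k-d)+1}$. The smooth map $(z,\Pi)\mapsto(\|z\|,\Pi)$ takes
values in a manifold of real dimension $2d(k-d)+1$, so it sends
these pairs to a set of measure zero. A pair $(t,\Pi)$ outside this
set, with $t$ small, gives a $d$-disc $\Delta_p\subset V$ centered
at $p$ whose boundary misses $N$.

Choose $\e_p>0$ such that all translates of $\Delta_p$ by vectors of
length at most $\e_p$ lie in $V$ and have their boundaries in $S$.
Finitely many of the open balls with center $p$ and radius $\e_p$
cover $\overline U$. The translates belonging to these finitely many
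points form the required family.
\end{proof}

\begin{theorem}\label{forward}
Let $f:X\rightarrow X$ be holomorphic. Then $\HH^{2k-1}(N^+(f)\cap
V)>0$ for every non-empty open set $V\subset X$.
\end{theorem}
\begin{proof}
Assume that the measure is zero. We may take $V$ to be a coordinate
chart. Let $U$ be a ball with $\overline U\subset V$. The open set
$S=\bigcup_{n\ge 1}f^{-n}(U)$ contains $V\setminus N^+(f)$, so Lemma
\ref{discs} applies with $d=1$. Since $\Gamma$ is compact, there is
an $M$ such that every point of $\Gamma$ is mapped into $U$ by one
of $f,\ldots,f^M$.

Let $a_n$ be the maximum of $\r\circ f^n$ on $G$. By the maximum
principle on the discs it is attained at some $z\in\Gamma$, and
$f^j(z)\in U\subset G$ for some $1\le j\le M$. For $n\ge M$ this
gives $a_n\le a_{n-j}$. So the sequence $\{a_n\}$ is bounded, and
all points of $U$ have bounded forward orbits. Then $U\subset
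N^+(f)$, contrary to the assumption.
\end{proof}

\begin{example}
Some convexity of $X$ is needed in Theorems \ref{main} and
\ref{forward}. On a compact complex torus, almost every translation
has all forward orbits dense.
\end{example}

\section{Full Orbits}

For full orbits we have to control two functions at the same time.
The minimum of two plurisubharmonic functions is in general not
plurisubharmonic, but it still obeys a maximum principle in
dimension at least two. This is known, see S\l odkowski \cite{sl},
and we include a proof of the case that we need.

\begin{lemma}\label{two}
Let $u_1$ and $u_2$ be smooth strictly plurisubharmonic functions on
a complex manifold of dimension at least two. Then $\min(u_1,u_2)$
has no local maximum.
\end{lemma}
\begin{proof}
In coordinates centered at a given point we can write
$$
u_i(z)=u_i(0)+\mathrm{Re}\,P_i(z)+Q_i(z)+o(\|z\|^2),
$$
where $P_i$ is a holomorphic polynomial with $P_i(0)=0$ and $Q_i$ is
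a positive definite Hermitian form. The analytic set $\{P_1=P_2\}$
has positive dimension at the origin, so it contains the image of a
non-constant holomorphic map $\phi$ of the unit disc with
$\phi(0)=0$. The function $P_1\circ\phi$ is either identically zero
or open. Hence there are points $z\ne 0$ arbitrarily close to the
origin with $\mathrm{Re}\,P_1(z)=\mathrm{Re}\,P_2(z)\ge 0$. At these
points $u_1(z)>u_1(0)$ and $u_2(z)>u_2(0)$.
\end{proof}

The next proposition is the central step of the paper.

\begin{proposition}\label{passage}
Let $f\in\Aut(X)$, let $G\subset X$ be compact, and let $G_0\subset
G$. Assume the following.

\noindent (a) Every point of $G_0$ lies on a two-dimensional,
locally closed complex submanifold that is contained in $G$.

\noindent (b) There is an $M$ such that $G\subset\bigcup_{|n|\le
M}f^n(G_0)$.

\noindent Then there is a compact set $L\supset G$ such that for
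every point of $G$, the forward orbit or the backward orbit is
contained in $L$.
\end{proposition}
\begin{proof}
Choose $r$ so large that $L=\{\r\le r\}$ contains $f^n(G)$ for all
$|n|\le M$. Call $z,f(z),\ldots,f^{m-1}(z)$ a \emph{passage} of
length $m$ if all these points lie in $L$, at least one of them lies
in $G$, and neither $f^{-1}(z)$ nor $f^m(z)$ lies in $L$. A point of
$G$ whose orbit leaves $L$ in both directions belongs to a passage,
so we must show that passages do not exist.

Note first that every passage contains a point of $G_0$. Indeed, it
contains some $x\in G$, and by (b) we have $f^n(x)\in G_0$ for some
$|n|\le M$. All iterates of $x$ between times $0$ and $n$ lie in
$L$, so $f^n(x)$ belongs to the same passage.

Now assume that passages exist, and let $m$ be the least length of a
passage. Let $C$ be the compact set of those $z$ for which
$z,\ldots,f^{m-1}(z)$ all lie in $L$ and at least one of them lies
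in $G$. Define
$$
u=\min(\r\circ f^{-1},\ \r\circ f^m).
$$
The passages of length $m$ start exactly at the points of $C$ where
$u>r$. Let $z_0$ be a point where $u|_C$ is maximal. Then
$u(z_0)>r$, so $z_0$ starts a passage, and $f^i(z_0)\in G_0$ for
some $0\le i<m$. Let $Y\subset G$ be a two-dimensional submanifold
through $f^i(z_0)$.

Take $z\in f^{-i}(Y)$ so close to $z_0$ that $u(z)>r$. Then
$f^i(z)\in G$, while $f^{-1}(z)$ and $f^m(z)$ lie outside $L$. So
$f^i(z)$ belongs to a passage that is part of $z,\ldots,f^{m-1}(z)$.
Since no passage is shorter than $m$, it is all of this segment.
Hence $z\in C$ and $u(z)\le u(z_0)$.

We have shown that the restriction of $u$ to the complex surface
$f^{-i}(Y)$ has a local maximum at $z_0$. Both $\r\circ f^{-1}$ and
$\r\circ f^m$ are strictly plurisubharmonic on this surface, so this
contradicts Lemma \ref{two}.
\end{proof}

The conclusion of Proposition \ref{passage} cannot hold on an open
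set in the presence of a dense orbit.

\begin{lemma}\label{transitive}
Let $f\in\Aut(X)$, and let $\O$ be an invariant open set that
contains an orbit which is dense in $\O$. If $W\subset\O$ is open
and non-empty, then $\bigcup_{n\ge 0}f^n(W)$ is unbounded.
\end{lemma}
\begin{proof}
Assume that the union lies in a compact set $L$. Write the dense
orbit as $x_n=f^n(x_0)$ with $x_0\in W$, so that $x_n\in L$ for
$n\ge 0$. Suppose that $x_a\notin L$ for some $a$. The orbit then
visits the non-empty open set $f^a(W)\setminus L$ infinitely often,
and it can do so only at negative times. Hence it visits $W$ at
arbitrarily negative times, which forces $x_a\in L$. So the whole
orbit lies in $L$, and $\O$ is bounded.

The components of $\O$ are therefore Kobayashi hyperbolic. Truncate
the Kobayashi distance at $1$, and put different components at
distance $1$. This gives a metric on $\O$ for which $f$ is an
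isometry. Two orbit closures of an isometry are equal or disjoint,
so every orbit in $\O$ is dense in $\O$. In particular each $z\in\O$
is a limit of points $f^{n_j}(z)$ with $|n_j|\rightarrow\infty$. As
$f^n(z)$ and $f^{-n}(z)$ have the same distance to $z$, we may take
$n_j>0$. The forward orbit of $z$ then accumulates at every point of
the orbit of $z$, so it is dense in $\O$. By Gottschalk's theorem
$\O$ is compact, which is impossible for a non-empty open subset of
$X$.
\end{proof}

\emph{Proof of Theorem \ref{main}.} Let $N$ be the set of points in
$\O$ whose orbit is not dense in $\O$, and assume that
$\HH^{2k-3}(N\cap V)=0$ for some coordinate chart $V\subset\O$. Then
some orbit is dense in $\O$. Let $U$ be a ball with $\overline
U\subset V$. The open set $S=\bigcup_{n\in\ZZ}f^n(U)$ contains
$V\setminus N$, so Lemma \ref{discs} applies with $d=2$.

Let $G_0$ be the union of the interiors of the discs. Then $U\subset
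G_0$ and $G=G_0\cup\Gamma$, and the compact set $\Gamma$ is covered
by finitely many of the sets $f^n(U)$. So the hypotheses of
Proposition \ref{passage} hold. It follows that $U$ is covered by
the two closed sets
$$
\bigcap_{n\ge 0}f^{-n}(L)\qquad\mathrm{and}\qquad\bigcap_{n\ge
0}f^{n}(L).
$$
One of them contains a non-empty open subset of $U$. This
contradicts Lemma \ref{transitive}, applied to $f$ or to $f^{-1}$.
\hfill $\Box$

\begin{corollary}
No real one-parameter group $\{\phi_t\}$ of automorphisms of $X$ has
all of its orbits dense.
\end{corollary}
\begin{proof}
Assume that all orbits are dense, and let $U$ be a small ball. Each
point of $\overline U$ has a neighborhood that is mapped into $U$
during some interval of time. By compactness, Proposition
\ref{passage} applies to $f=\phi_t$ for small $t>0$, with
$G=\overline U$ and $G_0=U$. So the flow has a bounded forward or
backward orbit. Its limit set is a non-empty compact invariant set,
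which is a contradiction.
\end{proof}

\begin{remark}
If one only wants to exclude minimality, one can take $G=\overline
U$ and $G_0=U$. The surface $Y$ may then be chosen freely, and the
Levi form of $\r$ is only used outside $L$. So the argument applies
to every non-compact complex manifold with a smooth exhaustion whose
Levi form has at least $k/2+1$ positive eigenvalues outside a
compact set. Indeed, any two such forms are positive on a common
plane.
\end{remark}

\section{Compact Sets Meeting Every Orbit}

A linear contraction of $\CC^k$ has a ball that meets every orbit.
We now show that attracting and repelling cycles are the only
possible source of this behavior.

We will use two standard facts. There is a holomorphic retraction
$\pi$ from a neighborhood of $X$ in $\CC^\nu$ onto $X$ (the
Docquier--Grauert theorem, see \cite{fo}). A holomorphic map of a
bounded domain in $\CC^\nu$ into a compact subset of that domain has
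an attracting fixed point, to which all forward orbits converge
\cite{eh}.

\begin{theorem}\label{compact}
Let $f\in\Aut(X)$, and suppose that a compact set $K$ meets every
orbit. Then there are finitely many attracting and repelling cycles
such that every point of $X$ tends to one of the attracting cycles
in forward time, or to one of the repelling cycles in backward time.
\end{theorem}
\begin{proof}
Let $U$ be a bounded open neighborhood of $K$. Proposition
\ref{passage} applies with $G=\overline U$ and $G_0=U$, and gives a
set $L=\{\r\le r\}$. Let $F^+$ be the set of points that have a
neighborhood $W$ for which $\bigcup_{n\ge 0}f^n(W)$ is bounded, and
define $F^-$ in the same way using $f^{-1}$. These sets are open and
invariant, and by Montel's theorem $\{f^{\pm n}\}_{n\ge 0}$ is a
normal family on $F^\pm$.

Our first aim is to show that $X=F^+\cup F^-$. If $z\notin L$, then
$f^m(z)\in U$ for some $m\ne 0$. Suppose that $m>0$. For $z'$ near
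$z$ the point $f^m(z')$ lies in $U$ and its backward orbit leaves
$L$, so its forward orbit stays in $L$. Hence $z\in F^+$. Likewise
$z\in F^-$ if $m<0$.

To treat the points of $L$, let $B=\{\r\le r+1\}$ and put
$s_t(z)=\pi(z+t)$ for $t\in\CC^\nu$. If $\d>0$ is small, then $s_t$
is locally biholomorphic near $B$ for all $\|t\|\le\d$. Define
$$
v_n^\pm(z)=\max\{\r(f^{\pm j}(s_t(z)))\mid 0\le j\le n,\
\|t\|\le\d\}.
$$
The compact set $\partial B$ lies in $F^+\cup F^-$. So after
shrinking $\d$ there is a constant $c$ with $\min(v_n^+,v_n^-)\le c$
on $\partial B$ for all $n$. At any interior point of $B$, the
values of $v_n^+$ and $v_n^-$ are attained by smooth strictly
plurisubharmonic functions that lie below $v_n^+$ and $v_n^-$. By
Lemma \ref{two} the function $\min(v_n^+,v_n^-)$ therefore has no
interior maximum, and it is at most $c$ on all of $B$. Since
$v_n^\pm$ increases with $n$, for each $z\in B$ one of the two
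sequences $\{v_n^\pm(z)\}$ is bounded. The points $s_t(z)$ fill a
neighborhood of $z$, so $z\in F^+\cup F^-$.

Next let $\Sigma$ be the open set of points near which
$f^{n_j}\rightarrow\Id$ uniformly for some sequence
$n_j\rightarrow\infty$. Near such a point we also have
$f^{-n_j}\rightarrow\Id$. Every orbit eventually stays in $L$ in one
of the two directions, so $\Sigma\subset L$. A point of
$\overline\Sigma$ has a connected neighborhood in $F^+$ or in $F^-$,
and by Vitali's theorem this neighborhood lies in $\Sigma$. So
$\Sigma$ is open, closed and bounded, and hence empty.

We claim that if $z\in F^+$, then no limit point $y$ of the forward
orbit of $z$ lies in $F^-$. Otherwise we can choose $n_j$ with
$n_{j+1}-n_j\rightarrow\infty$ such that $f^{n_j}\rightarrow h$ near
$z$, with $h(z)=y$, and $f^{-n_j}\rightarrow h'$ near $y$. Then
$h'\circ h=\Id$ near $z$, and
$$
f^{n_{j+1}-n_j}=f^{-n_j}\circ f^{n_{j+1}}\rightarrow\Id
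$$
near $z$. This is impossible because $\Sigma$ is empty.

Let $A$ be the closure of $\bigcup_{n\ge 0}f^n(\overline U\setminus
F^-)$. As $\overline U\setminus F^-$ is a compact subset of $F^+$,
the set $A$ is compact, and $A\subset X\setminus F^-\subset F^+$.
Let $y$ be a limit point of the forward orbit of some $z\in F^+$.
The backward orbit of $y$ is bounded, so its limit set contains an
orbit and meets $K$. Hence the backward orbit of $y$ enters $U$, and
by the claim it does so outside $F^-$. This shows that $y\in A$.

Cover $A$ by finitely many small balls, so that their union $D$ is
relatively compact in $F^+$. All limits of $\{f^n\}$ on $F^+$ take
values in $A$, so $f^m(\overline D)\subset D$ for some $m\ge 1$. The
set $D$ has finitely many components. Each of them is eventually
mapped by the iterates of $f^m$ to a component $D_0$ for which
$f^p(\overline D_0)\subset D_0$ for some $p\ge 1$. Applying
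\cite{eh} to $f^p\circ\pi$ on a bounded connected neighborhood of
$D_0$ in $\pi^{-1}(D_0)$, we see that $D_0$ is attracted to an
attracting periodic point of $f$. Every forward orbit in $F^+$
enters $D$, so $F^+$ is the union of the basins of finitely many
attracting cycles. The same argument for $f^{-1}$ describes $F^-$.
\end{proof}

\begin{corollary}
If $f\in\Aut(X)$ preserves a holomorphic volume form, or has a dense
orbit, then every compact subset of $X$ is missed by some orbit.
\end{corollary}
\begin{proof}
In the first case the Jacobian determinant along any cycle is $1$.
In the second case Lemma \ref{transitive} applies to $f$ and
$f^{-1}$. So in both cases $f$ has no attracting or repelling
cycles.
\end{proof}

\begin{example}
Theorem \ref{compact} needs both hypotheses on $X$. The map
$z\mapsto 2z$ has no cycles in $\CC^k\setminus\{0\}$, although a
spherical shell meets every orbit. For $k=1$ this manifold is Stein,
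and for $k\ge 2$ it has the right dimension.
\end{example}

\section{Automorphisms with Few Non-Dense Orbits}

We give $\Aut(\CC^k)$ the compact-open topology, in which it is a
completely metrizable topological group. Points are written as
$(z,w)\in\CC\times\CC^{k-1}$. Let $\tau(z,w)=(z+1,w)$, and let $\TT$
be the closure of the set of conjugates of $\tau$. Then $\TT$ is a
Baire space, and it is invariant under conjugation.

\begin{theorem}\label{examples}
There is a dense $G_\d$-set of automorphisms $f\in\TT$ with the
following properties.

\noindent (a) No point has a bounded forward or backward orbit.

\noindent (b) We have $f^{n_j}\rightarrow\Id$ for some sequence
$n_j\rightarrow\infty$.

\noindent (c) The sets $N(f)$ and $N^+(f)$ coincide and have
Hausdorff dimension $2k-1$.
\end{theorem}

To stay inside $\TT$ we make the perturbations by conjugating
periodic maps, as in the method of Anosov and Katok \cite{ak} and
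Fathi and Herman \cite{fh}. The device of cutting a slit so that
Runge's theorem applies is borrowed from Section 5 of \cite{pvw}.

Let $e_1=(1,0,\ldots,0)\in\CC^{k-1}$. For $q\ge 2$, $\zeta=\exp(2\pi
i/q)$ and $\e\ge 0$ define
$$
R_\e(z,w)=(\zeta z,\ w+\e e_1).
$$
If $\e>0$, then $R_\e$ becomes $\tau$ in the coordinates
$$
\bigl(w_1/\e,\ z\exp(-2\pi i w_1/(q\e)),\ w_2,\ldots,w_{k-1}\bigr).
$$
So $R_\e\in\TT$ for all $\e\ge 0$. Conversely, the map $(\zeta
z+1,w)$ is conjugate to $R_0$ and tends to $\tau$ as
$q\rightarrow\infty$. Hence the conjugates of the periodic maps
$R_0$, with $q\ge 2$, are dense in $\TT$.

\begin{lemma}\label{slit}
Let $q\ge 2$ and let $U\subset\CC^k$ be open and non-empty. There is
a union $Z$ of $q$ closed real half-hyperplanes with the following
property. For every compact set $K$ disjoint from $Z$ there is an
automorphism $H$ commuting with $R_0$ such that, for all small
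$\e>0$, the forward orbit of every point of $K$ under $H^{-1}\circ
R_\e\circ H$ enters $U$.
\end{lemma}
\begin{proof}
Translations in $w$ commute with $R_\e$, so we may assume that
$(z_0,0)\in U$ for some $z_0\ne 0$. Let $Z$ be the set of points for
which $z^q$ lies on the ray $[0,\infty)\cdot z_0^q$.

Given $K$, choose a closed sector $P$ of an annulus, disjoint from
this ray, such that $z^q\in P$ on $K$. Let $\ell(\xi)$ be a branch
of $\log(\xi/z_0^q)$ near $P$. Choose $0<\gamma<1/4$ so small that
$$
U_0=\{|z-z_0|\le 2\gamma,\ \|w\|\le 2\gamma\}
$$
is contained in $U$, and that on $U_0$ the values of $z^q$ lie in a
closed disc $P_0$ disjoint from $P$. Choose $\d>0$ with
$\d|\ell|<\gamma/4$ on $P$.

The set $P\cup P_0$ has connected complement, and so does the union
of the discs $\{|t|\le 3\gamma\}$ and $\{|t+1|\le\gamma\}$. By
Runge's theorem there are polynomials $a_j$, $b_j$, $c_j$ in one
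variable such that, uniformly,
\begin{align*}
&a_j\rightarrow 0,\quad b_j\rightarrow 0 &&\mathrm{on}\ P_0,\\
&a_j+j\rightarrow 0,\quad b_j\rightarrow\d\ell-1 &&\mathrm{on}\ P,\\
&c_j\rightarrow 0 &&\mathrm{on}\ \{|t|\le 3\gamma\},\\
&c_j(t)\rightarrow-(t+1)/(q\d) &&\mathrm{on}\ \{|t+1|\le\gamma\}.
\end{align*}
The automorphisms
$$
\Phi_j(z,w)=\bigl(z,\ e^{a_j(z^q)}w+b_j(z^q)e_1\bigr),\qquad
\Psi_j(z,w)=\bigl(ze^{c_j(w_1)},\ w\bigr)
$$
commute with $R_0$. The composition $H_j=\Psi_j\circ\Phi_j$
converges uniformly to the identity on $U_0$, and on $K$ it
converges uniformly to
$$
(z,w)\mapsto\bigl(ze^{-\ell(z^q)/q},\ (\d\ell(z^q)-1)e_1\bigr).
$$
The first coordinate of this limit is a $q$-th root of $z_0^q$.

Let $H=H_j$ for a large $j$. By Brouwer's fixed point theorem
$H(U_0)$ contains $U_1=\{|z-z_0|\le\gamma,\ \|w\|\le\gamma\}$.
Moreover every $(z,w)\in H(K)$ satisfies $\|w+e_1\|<\gamma/2$ and
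$|z-\zeta^l z_0|<\gamma$ for some integer $l$. If $0<q\e<\gamma/2$,
choose $n>0$ with $\zeta^{n+l}=1$ and $|n\e-1|\le q\e$. Then
$R_\e^n(z,w)\in U_1\subset H(U)$, as required.
\end{proof}

\emph{Proof of Theorem \ref{examples}.} Let $B_m$ be the closed ball
of radius $m$ about the origin. The maps $f\in\TT$ with
$f^n(B_m)\cap B_m=\emptyset$ for some $n\ge 1$ form an open set that
contains all conjugates of $\tau$. The maps with $\|f^n-\Id\|<1/m$
on $B_m$ for some $n\ge m$ form an open set that contains all
periodic maps in $\TT$. Both sets are dense, and intersecting over
$m$ gives (a) and (b).

Now fix a non-empty open set $U$, an integer $m\ge 1$ and a rational
number $s>2k-1$. Let $\mathcal{V}$ be the set of $f\in\TT$ for which
there is a finite union $W$ of open balls, with radii $r_i$, such
that
$$
\sum r_i^s<\frac{1}{m}\qquad\mathrm{and}\qquad B_m\setminus
W\subset\bigcup_{n\ge 0}f^{-n}(U).
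$$
This set is open, because $B_m\setminus W$ is compact.

To see that $\mathcal{V}$ is dense it is enough to approximate a map
$f=h\circ R_0\circ h^{-1}$. Let $Z$ be given by Lemma \ref{slit} for
the open set $h^{-1}(U)$. The compact set $h(Z)\cap B_m$ is null for
$\HH^s$, so it is covered by a finite union $W$ of open balls with
$\sum r_i^s<1/m$. Apply the lemma to $K=h^{-1}(B_m\setminus W)$. For
small $\e>0$ the map
$$
h\circ H^{-1}\circ R_\e\circ H\circ h^{-1}
$$
lies in $\mathcal{V}$, and it tends to $f$ as $\e\rightarrow 0$
because $H$ commutes with $R_0$.

Intersect the sets $\mathcal{V}$ over all $m$, all $s$ and all $U$
in a countable basis. For $f$ in the intersection, the points whose
forward orbit misses a given $U$ form a null set for every $\HH^s$
with $s>2k-1$. So $N^+(f)$ has dimension at most $2k-1$, and
equality holds by Theorem \ref{forward}. Finally, (b) implies that
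each forward orbit accumulates at all points of the full orbit, so
that $N(f)=N^+(f)$. \hfill $\Box$

\begin{remark}
Two questions are left open. By Theorems \ref{main} and
\ref{examples}, the infimum of the Hausdorff dimension of $N(f)$
over $\Aut(\CC^k)$ lies between $2k-3$ and $2k-1$, and we do not
know its value. We also do not know whether attracting and repelling
cycles can occur together in Theorem \ref{compact}. If only one kind
occurs, then connectedness shows that $X$ is the basin of a single
fixed point of $f$ or of $f^{-1}$.
\end{remark}

\end{document}
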